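\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,times,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Max}[1]{\textup{\textsc{Max}}(#1)}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Approximating first-order maximisation problems\\
on monadically dependent graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dvo\v r\'ak proved that monotone maximisation problems definable in
first-order logic have constant-factor approximations on graph classes of
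bounded expansion. He asked whether they can be approximated within a factor
of $n^{o(1)}$ on nowhere dense classes.

We show that they can, in polynomial time and with arbitrary nonnegative
weights. Our result holds on all monadically dependent classes, which also
include all classes of bounded twin-width. No decomposition has to be supplied
with the input. For hereditary classes this is the exact boundary: on every
hereditary class that is not monadically dependent, some problem of this kind
is NP-hard to approximate within $n^\delta$, for some $\delta>0$.

The proof adapts the recursion of Grohe, Kreutzer and Siebertz, which alternates
between splitting a graph by a few vertices and passing to the clusters of a
sparse neighbourhood cover. We make this recursion work at unbounded depth.
\end{abstract}

\section{Introduction}

An algorithmic meta theorem solves all problems that can be specified in some
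logic on all graphs from some class. For decision problems in first-order logic,
the reach of such theorems is now well understood. Grohe, Kreutzer and
Siebertz~\cite{GKS} proved that first-order model checking is fixed-parameter
tractable on nowhere dense classes. Very recently, Dreier, M\"ahlmann and
Toru\'nczyk~\cite{DMT26} extended this to all \emph{monadically dependent}
classes, that is, to the classes in which no first-order formula can encode all
graphs, even with the help of vertex colours. Nowhere dense classes~\cite{AA}
and classes of bounded twin-width~\cite{BKTW} are monadically dependent, and
among hereditary classes no further extension is to be expected~\cite{DMT24}.

This paper is about optimisation. A first-order formula $\phi(X)$ with a free set
variable defines the problem $\Max\phi$ of finding a vertex set of maximum weight
that satisfies $\phi$. We call $\phi$ \emph{monotone} if subsets of feasible sets
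are feasible. Independent sets, cliques, distance-$d$ independent sets and sets
inducing subgraphs of maximum degree at most $d$ are examples. Solutions may be
arbitrarily large, so a model-checking algorithm does not find them.

Dvo\v r\'ak~\cite{Dvo22} showed that all these problems have constant-factor
approximations on classes of bounded expansion. His proof uses a quantifier
elimination procedure that is specific to such classes, and he left open whether
a ratio of $n^{o(1)}$ can be achieved on nowhere dense classes. We answer this
question in a stronger form.

\begin{theorem}\label{thm:main}
Let $\CC$ be a monadically dependent class and let $\phi$ be a monotone
first-order formula. There is a deterministic polynomial-time algorithm that
approximates $\Max\phi$ within a factor of $n^{o(1)}$ on weighted $n$-vertex
graphs from $\CC$.
\end{theorem}

As in~\cite{Dvo22}, we can also allow several free set variables and
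quantification over subsets of the solution. This covers, for instance, the
maximum weight induced forest and the maximum weight induced planar subgraph.
The corresponding colouring problems can be approximated within $n^{o(1)}$ as
well (Corollary~\ref{cor:colour}). Moreover, Theorem~\ref{thm:main} cannot be
extended to any other hereditary class.

\begin{theorem}\label{thm:hard}
Let $\CC$ be a hereditary class that is not monadically dependent. There are a
monotone first-order formula $\phi$ and a $\delta>0$ such that it is NP-hard to
approximate $\Max\phi$ within a factor of $n^\delta$ on $\CC$, even with unit
weights.
\end{theorem}

Theorem~\ref{thm:hard} is a quick consequence of a result of~\cite{DMT24}. The
work lies in Theorem~\ref{thm:main}.

Approximation meta theorems go back to Papadimitriou and Yannakakis~\cite{PY}.
Dawar, Grohe, Kreutzer and Schweikardt~\cite{DGKS} gave approximation schemes for
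first-order optimisation problems on classes with excluded minors. Besides the
result mentioned above, Dvo\v r\'ak~\cite{Dvo22} obtained approximation schemes
on efficiently fractionally treewidth-fragile classes. All these classes have
bounded expansion. Beyond bounded expansion, the results that we know of concern
individual problems. Distance-$d$ independence and domination can be approximated
in terms of weak colouring numbers~\cite{Dvo13}, which are $n^{o(1)}$ on nowhere
dense classes. Berg\'e, Bonnet, D\'epr\'es and Watrigant~\cite{BBDW} gave
$n^\epsilon$-approximations for independent set, colouring and several related
problems on graphs of bounded twin-width, provided that a contraction sequence is
part of the input. Our algorithm needs only the graph. It does not use the
model-checking algorithm of~\cite{DMT26} or the merge sequences of~\cite{DMPT26}.
From the theory of monadic dependence it takes two facts:
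flip-separability~\cite{Sep} and almost linear neighbourhood
complexity~\cite{NC}.

Our plan is to partition the vertex set into $n^{o(1)}$ parts such that the best
solution contained in any one part can be computed exactly. By monotonicity, one
of these solutions is good enough. Feasibility must always be evaluated in the
whole graph, because the quantifiers of $\phi$ also range over the other parts.

We find the parts by the method of~\cite{GKS}. That method alternates two
operations: it passes to the clusters of a sparse neighbourhood cover, and it
splits each cluster by removing a few vertices. A rank-preserving locality
theorem keeps the relevant radius from growing, and the splitter game shows that
the recursion has bounded depth. The last point is essential in~\cite{GKS}, since
every level costs a factor of $n^\epsilon$ and adds new colours to the graph. On
monadically dependent classes, which may contain large half-graphs, we have no
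such bound, and our recursion may have logarithmic depth. The following three
ingredients make this affordable.

\begin{itemize}
\item A canonical way of \emph{splitting a graph by a set $Z$ of vertices}
(Section~\ref{sec:split}). It replaces Splitter's move. The split graph is
defined by one formula, whatever the size of $Z$, and it only loses edges when
$Z$ grows.
\item \emph{Neighbourhood covers at a chosen scale} (Section~\ref{sec:covers}).
Their overlap is bounded in terms of the number of clusters rather than the
number of vertices. Thus a level that makes little progress also costs little.
\item A \emph{rank-preserving recursion} (Section~\ref{sec:dec}). Every piece is
shielded from the other pieces by a fixed number of layers, across which the
adjacency matrix has bounded rank. Neither the number of layers nor the rank
deteriorates with the depth.
\end{itemize}

Section~\ref{sec:local} shows how to optimise over one part, and
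Section~\ref{sec:alg} proves the two theorems.

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Graphs.}
Graphs are finite, simple and undirected. A class is \emph{hereditary} if it is
closed under induced subgraphs. We write $[p]=\{1,\dots,p\}$. For a vertex set $X$
of a graph $H$, let $N_r^H(X)$ be the set of vertices at distance at most $r$ from
$X$. The \emph{$r$-ball} around $v$ is $N_r^H(v)=N_r^H(\{v\})$. We write $N(v)$
and $N[v]$ for the open and the closed neighbourhood of $v$.

When the graph $G$ is clear, $V$ is its vertex set and $E$ is its adjacency matrix
over the two-element field; in particular, $E(v,v)=0$. For $U,W\subseteq V$, let
$E[U,W]$ be the submatrix with rows $U$ and columns $W$, and let $\rk(U,W)$ be its
rank. A matrix of rank $K$ has at most $2^K$ distinct rows.

\smallskip\noindent\textbf{Logic.}
A \emph{coloured graph} is a graph with finitely many unary relations. We write
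$\mathfrak A\equiv_q\mathfrak B$ if two structures satisfy the same first-order
sentences of quantifier rank at most $q$. Equivalently, Duplicator wins the
$q$-round Ehrenfeucht--Fra\"iss\'e game on them~\cite{EFT}. The classes of
$\equiv_q$ are the \emph{$q$-types}. For a fixed vocabulary there are finitely
many $q$-types, and the $q$-type of a coloured graph with $n$ vertices can be
computed by brute force in time $O(n^{q+2})$.

\smallskip\noindent\textbf{Maximisation problems.}
We use the setting of~\cite{Dvo22}. A \emph{selection} is a tuple
$\bar X=(X_1,\dots,X_p)$ of vertex sets. It is a selection \emph{over} $U$ if all
$X_i$ are subsets of $U$. Unions and intersections are taken componentwise.
A \emph{solution-restricted formula} has the form
\begin{equation}\label{eq:phi}
\phi(\bar X)=\Bigl(Q_1Y_1\subseteq\bigcup_iX_i\Bigr)\cdots
\Bigl(Q_\ell Y_\ell\subseteq\bigcup_iX_i\Bigr)\;\psi(\bar X,\bar Y),
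\end{equation}
where $Q_1,\dots,Q_\ell\in\{\exists,\forall\}$ and $\psi$ is first-order. The
quantifiers of $\psi$ range over all vertices. First-order formulas are the case
$\ell=0$. A selection is \emph{feasible} if it satisfies $\phi$. The only
consequence of monotonicity that we need is the following, and we take it as the
definition: $\phi$ is \emph{monotone} on $\CC$ if, in every $G\in\CC$, feasibility
of $\bar X$ implies feasibility of $\bar X\cap U$ for all $U\subseteq V$.

An instance of $\Max\phi$ consists of a graph and nonnegative integers $w(v,I)$
for $v\in V$ and $I\subseteq[p]$, with $w(v,\emptyset)=0$. The task is to find a
feasible selection that maximises
\[
w(\bar X)=\sum_{v\in V}w\bigl(v,\{i:v\in X_i\}\bigr).
\]
For monotone $\phi$, a feasible selection exists exactly if the empty one is
feasible. We assume that this is the case.

\section{Monadically Dependent Classes of Graphs}\label{sec:md}

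Let $\theta(x,y)$ be a first-order formula. For a coloured graph $G$, let
$\theta(G)$ be the graph on $V(G)$ in which distinct $u,v$ are adjacent if
$G\models\theta(u,v)\vee\theta(v,u)$. For a class $\CC$, let $\theta(\CC)$ consist
of all induced subgraphs of the graphs $\theta(G)$, where $G$ ranges over the
colourings of graphs in $\CC$.

\begin{definition}
A class $\CC$ is \emph{monadically dependent} if there is no formula $\theta$ such
that $\theta(\CC)$ is the class of all graphs.
\end{definition}

Formulas can be substituted into one another. Hence $\theta(\CC)$ is monadically
dependent whenever $\CC$ is.

An \emph{$h$-flip} of $G$ is obtained by partitioning $V$ into at most $h$ parts
and complementing the adjacency between some pairs of parts, where a part may be
paired with itself. The first result that we use is known as flip-separability.

\begin{lemma}[Bonnet et al.~\cite{Sep}]\label{lem:sep}
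Let $\CC$ be monadically dependent, $r\ge1$ and $\eta>0$. There is an $h$ such
that for every $G\in\CC$ and every $\mu:V\to\mathbb R_{\ge0}$ there is an $h$-flip
$G'$ of $G$ with $\mu(N_r^{G'}(v))\le\eta\mu(V)$ for all vertices $v$ satisfying
$\mu(v)\le\eta\mu(V)$.
\end{lemma}

The second result bounds the number of \emph{traces} of neighbourhoods on a set.

\begin{lemma}[Dreier et al.~\cite{NC}]\label{lem:nc}
Let $\CC$ be monadically dependent and $\gamma>0$. There is a $c$ such that for
every $G\in\CC$ and every nonempty $Y\subseteq V$,
\[
|\{N(v)\cap Y:v\in V\}|\le c|Y|^{1+\gamma}.
\]
\end{lemma}

The same holds for closed neighbourhoods, which have at most $|Y|$ further traces.
The lemma also implies that the set systems $\{N(v):v\in V\}$ have bounded
VC-dimension on $\CC$. We need a standard consequence of this.

\begin{lemma}\label{lem:dual}
Let $\CC$ be monadically dependent. There is a $t$ such that for all $G\in\CC$ and
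all nonempty $P,Q\subseteq V$ there is a set $Y$ of at most $t$ vertices with one
of the following properties.
\begin{enumerate}
\item[(a)] $Y\subseteq Q$, and for every $u\in P$ there is a $z\in Y$ with
$E(u,z)=1$.
\item[(b)] $Y\subseteq P$, and for every $v\in Q$ there is a $z\in Y$ with
$E(z,v)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply the minimax theorem to the real $0$-$1$ matrix $E[P,Q]$. Either some
probability distribution on $Q$ gives mass at least $1/2$ to every set
$Q\cap N(u)$ with $u\in P$, or some distribution on $P$ gives mass at least $1/2$
to every set $P\setminus N(v)$ with $v\in Q$. Both set systems have bounded
VC-dimension. By the $\epsilon$-net theorem~\cite{HW}, a bounded number of
vertices meets all sets of the system in question.
\end{proof}

\section{Splitting a Graph by Few Vertices}\label{sec:split}

For $Z\subseteq V$, write $u\approx_Z u'$ if $E(u,z)=E(u',z)$ for all $z\in Z$.
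This equivalence relation has at most $2^{|Z|}$ classes.

\begin{definition}[Split graph]
The graph $G_Z$ has vertex set $V$. Distinct vertices $u,v$ are adjacent in $G_Z$
if there are $u'\approx_Z u$ and $v'\approx_Z v$ such that
\[
E(u,v')=E(u',v')=E(u',v)\ne E(u,v).
\]
\end{definition}

One should think of the edges of $G_Z$ as the pairs whose adjacency is not
explained by $Z$. The aim of this section is to make all balls of $G_Z$ small.

\begin{theorem}\label{thm:split}
Let $\CC$ be monadically dependent and $\rho\ge1$. There are an integer $s_0\ge1$
and a polynomial-time algorithm that, given $G\in\CC$, an integer $a\ge2$ and a
set $A\subseteq V$ with $|A|\ge2a$, computes a set $Z$ with $|Z|\le2s_0a^2$ such
that every $\rho$-ball of $G_Z$ contains at most $|A|/a$ vertices of $A$.
\end{theorem}

Note that the degree of the polynomial does not depend on $a$. We first collect
the basic properties of split graphs.

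\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(1)] If $Z\subseteq Z'$, then $G_{Z'}$ is a subgraph of $G_Z$.
\item[(2)] There is a single first-order formula that defines $G_Z$ in the
coloured graph $(G,Z)$, for all $G$ and $Z$.
\item[(3)] If $U,W\subseteq V$ are disjoint and $G_Z$ has no edge between them,
then $\rk(U,W)\le2^{|Z|+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements are immediate from the definition. For (3), let $P,Q$ be
classes of $\approx_Z$, and let $u,u'\in U\cap P$ and $v,v'\in W\cap Q$. Suppose
that $E(u,v)+E(u,v')+E(u',v)+E(u',v')=1$. Then three of the four entries are equal
and the fourth is different. The pair belonging to the fourth entry is an edge of
$G_Z$, which is impossible. So all these sums vanish. Fixing $u'$ and $v'$, we see
that on $(U\cap P)\times(W\cap Q)$ we can write
$E(u,v)=\alpha_{P,Q}(u)+\beta_{P,Q}(v)$.

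For every class $Q$, the $\alpha$-terms in the columns $W\cap Q$ form a matrix of
rank at most one. The same holds for the $\beta$-terms in the rows $U\cap P$, for
every class $P$. Thus $E[U,W]$ is a sum of at most $2\cdot2^{|Z|}$ matrices of rank
at most one.
\end{proof}

Next we show that split graphs separate vertices as well as flips do. The idea of
replacing a flip by one that is definable from few vertices, using
Lemma~\ref{lem:dual}, is due to Bonnet et al.~\cite{BDG}; see
also~\cite{Tor,Sep}. We give a proof of the variant that we need.

\begin{lemma}\label{lem:convert}
Let $\CC$ be monadically dependent and $h\ge1$. There is an $s$ such that for
every $h$-flip $G'$ of a graph $G\in\CC$ there is a set $Z$ with $|Z|\le s$ such
that the ends of every edge of $G_Z$ have distance at most $21$ in $G'$.
\end{lemma}
\begin{proof}
All distances in this proof are measured in $G'$, whereas $E$ refers to $G$. Let
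$P_u$ denote the part containing $u$. There is a symmetric $0$-$1$ function
$\delta$ on pairs of parts such that
\begin{equation}\label{eq:default}
\dist(u,v)>1\quad\Longrightarrow\quad E(u,v)=\delta(P_u,P_v).
\end{equation}
Such a function also exists for every refinement of the partition.

Call a part \emph{spread} if it contains three vertices at pairwise distance
greater than $2$. Any other part is covered by two $2$-balls. We divide it into at
most two \emph{narrow} parts, in each of which all distances are at most $4$. Now
there are at most $2h$ parts. Let $Z$ consist of three vertices at pairwise
distance greater than $2$ from each spread part, one vertex from each narrow part,
and a set $Y$ as in Lemma~\ref{lem:dual} for each ordered pair of parts. Then
$|Z|\le6h+4h^2t$. We write $\approx$ for $\approx_Z$.

If $u\approx u'$ and $Q$ is spread, then one of the three vertices chosen in $Q$
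has distance greater than $1$ from both $u$ and $u'$. Therefore
\begin{equation}\label{eq:spread}
u\approx u'\text{ and $Q$ spread}\quad\Longrightarrow\quad
\delta(P_u,Q)=\delta(P_{u'},Q).
\end{equation}

\begin{claim}
If $u\approx u'$, $v\approx v'$, $\dist(u,v)>7$ and $\dist(u',v')>7$, then
$E(u,v)=E(u',v')$.
\end{claim}

Suppose not, say $E(u,v)=1$ and $E(u',v')=0$. Then $\delta(P_u,P_v)=1$ and
$\delta(P_{u'},P_{v'})=0$. Consider the set $Y$ chosen for the pair
$(P_u,P_{v'})$.

In case (a) of Lemma~\ref{lem:dual}, there is a $z\in Z\cap P_{v'}$ with
$E(u,z)=1$. Then also $E(u',z)=1$, so $\dist(u',z)\le1$ by \eqref{eq:default}. As
$\dist(u',v')>5$, the part $P_{v'}$ is not narrow, so it is spread. Now
\eqref{eq:spread} gives $\delta(P_u,P_{v'})=0$, and hence $\dist(u,z)\le1$. Since
$v\approx v'$ and $\delta(P_u,P_v)\ne\delta(P_u,P_{v'})$, the part $P_u$ is narrow
by \eqref{eq:spread}. Let $y\in Z\cap P_u$. Then $\dist(y,v)>1$, so $E(y,v)=1$.
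It follows that $E(y,v')=1$ and thus $\dist(y,v')\le1$. The sequence
$u',z,u,y,v'$ shows that $\dist(u',v')\le1+1+4+1=7$, a contradiction.

In case (b), there is a $z\in Z\cap P_u$ with $E(z,v')=0$. The same argument
applies with $0$ and $1$ exchanged and with $v',u',v,u$ in the roles of
$u,v,u',v'$. It gives $\dist(u,v)\le7$. This proves the claim.

Finally, let $uv$ be an edge of $G_Z$ with witnesses $u',v'$, and suppose that
$\dist(u,v)>7$. Each of the pairs $(u,v')$, $(u',v')$ and $(u',v)$ has an entry
different from $E(u,v)$. By the claim, each of them has distance at most $7$.
Hence $\dist(u,v)\le21$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Apply Lemma~\ref{lem:sep} with radius $42\rho$ and $\eta=1/2$, followed by
Lemma~\ref{lem:convert}. This gives an $s_0\ge1$ with the following property. For
every $G\in\CC$ and every $B\subseteq V$ with $|B|\ge2$, there is a set $Z'$ with
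$|Z'|\le s_0$ such that every $2\rho$-ball of $G_{Z'}$ contains at most $|B|/2$
vertices of $B$. (Let $\mu$ be the indicator function of $B$.) We can find $Z'$ by
exhaustive search in time $n^{s_0+O(1)}$.

Start with $Z=\emptyset$. As long as some $\rho$-ball of $G_Z$ meets $A$ in a set
$B$ with $|B|>|A|/a$, find $Z'$ for this $B$ and add it to $Z$. To bound the number
of rounds, count the ordered pairs in $A\times A$ at distance at most $2\rho$ in
$G_Z$. By Lemma~\ref{lem:basic}(1), no new pair ever enters the count. All pairs
in $B\times B$ are counted before the round, and at most half of them afterwards.
So the count drops by more than $|A|^2/(2a^2)$, and there are at most $2a^2$
rounds. As $a\le n$, the running time is $n^{s_0+O(1)}$.
\end{proof}

\section{Neighbourhood Covers at a Chosen Scale}\label{sec:covers}

The covers of~\cite{GKS} have overlap $n^\epsilon$, and so do the covers that
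Dreier et al.~\cite{DEM} derive from neighbourhood complexity. We cannot afford
to lose such a factor in a step that shrinks the pieces only by a constant
factor. In this section we cover a suitable induced subgraph by $M$ clusters with
average overlap $O(M^\gamma)$, and extract pieces that are roughly $M$ times
smaller than the graph. The theorem records the resulting balance between loss
and progress.

\begin{theorem}\label{thm:cover}
There is a polynomial-time algorithm with the following properties. Its input is
a graph $\Gamma$ with $n\ge1$ vertices in which every closed neighbourhood has at
most $n/a$ vertices, for some $a\ge2$. Its output is a nonempty family of disjoint
nonempty sets $A_1,\dots,A_m$ such that every $A_i$ is contained in a closed
neighbourhood and no edge joins two different sets.

Furthermore, for every monadically dependent class $\DD$ and every
$0<\epsilon<1$ there is an $a_0$ such that, if $\Gamma\in\DD$ and $a\ge a_0$, then
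\begin{equation}\label{eq:balance}
\sum_{i=1}^m|A_i|^{1-\epsilon}\ge n^{1-\epsilon}.
\end{equation}
\end{theorem}

We first choose the scale. Start with $R=V(\Gamma)$. While $R\ne\emptyset$, choose
a \emph{centre} $z\in R$ that maximises $|N[z]\cap R|$, and remove the \emph{star}
$N[z]\cap R$ from $R$. A star has \emph{level} $j$ if its size lies in the interval
$(n2^{-j-1},n2^{-j}]$. Every level that occurs satisfies $2^{j+1}>a$, and in
particular $j\ge1$. As $\sum_{j\ge1}1/(j(j+1))=1$, we can choose a level $j$ such
that the union $U$ of its stars satisfies
\[
|U|\ge\frac n{j(j+1)}.
\]
Let $T_1,\dots,T_M$ be these stars, let $z_1,\dots,z_M$ be their centres, and let
$\Delta=n2^{-j}$. Then
\begin{equation}\label{eq:scale}
\Delta/2<|T_i|\le\Delta,\qquad M\Delta<2|U|,\qquad
|N[x]\cap U|\le\Delta\ \text{ for all }x\in U.
\end{equation}
The last inequality holds because $U\subseteq R$ at the moment when the first star
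of level $j$ is chosen.

Let $U'$ be the set of all $x\in U$ such that $N[x]$ contains at most four of the
centres $z_i$. By \eqref{eq:scale}, a vertex of $U$ has on average fewer than two
of these centres in its closed neighbourhood. Thus $|U'|\ge|U|/2$. For $y\in U$
define
\[
L(y)=\{i\in[M]:N[y]\cap T_i\cap U'\ne\emptyset\},
\qquad\text{and let}\qquad D=\frac1{|U'|}\sum_{y\in U'}|L(y)|.
\]
The clusters $\{y\in U':i\in L(y)\}$ cover all closed neighbourhoods of
$\Gamma[U']$, and $D\ge1$ is their average overlap.

\begin{lemma}\label{lem:overlap}
Suppose that the closed neighbourhoods of $\Gamma$ have at most $c|Y|^{1+\gamma}$
traces on every nonempty set $Y$. Then $D\le320\,c\,(2M)^\gamma$.
\end{lemma}
\begin{proof}
For all $y\in U$ and $i\in L(y)$, fix a witness
$x(y,i)\in N[y]\cap T_i\cap U'$. Then choose $y_h\in T_h$ uniformly and
independently for $h\in[M]$. Call a pair $(h,i)$ \emph{good} if $i\in L(y_h)$ and
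$N[x(y_h,i)]$ contains at most five of the vertices $y_1,\dots,y_M$.

Condition on $y_h$, let $i\in L(y_h)$, and let $x=x(y_h,i)$. By \eqref{eq:scale},
the expected number of indices $h'\ne h$ with $y_{h'}\in N[x]$ is at most
\[
\sum_{h'}\frac{|N[x]\cap T_{h'}|}{|T_{h'}|}\le2.
\]
By Markov's inequality, $(h,i)$ is good with probability at least $1/2$. Hence the
expected number of good pairs is at least
\[
\frac12\sum_{h=1}^M\frac1{|T_h|}\sum_{y\in T_h}|L(y)|
\ge\frac1{2\Delta}\sum_{y\in U}|L(y)|.
\]

Now let $Y=\{z_1,\dots,z_M,y_1,\dots,y_M\}$. If $(h,i)$ is good, then $y_h$ and
$z_i$ both lie in the trace $N[x(y_h,i)]\cap Y$. This trace contains at most four
of the centres and at most five of the sampled vertices. Any one such trace
accounts for at most $20$ pairs. So there are never more than
$20c(2M)^{1+\gamma}$ good pairs. Comparing the two bounds and using
$M\Delta<2|U|$, we obtain
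\[
\sum_{y\in U}|L(y)|\le40c(2M)^{1+\gamma}\Delta\le160c(2M)^\gamma|U|.
\]
The lemma follows because $|U'|\ge|U|/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
For $J\subseteq[M]$ and $i\in J$, let
\[
A_i=\{y\in T_i\cap U':L(y)\cap J=\{i\}\}.
\]
These sets are disjoint, and $A_i\subseteq N[z_i]$. If $y\in A_i$ is adjacent to
$y'\in A_{i'}$, then $i'\in L(y)\cap J$ and hence $i'=i$.

Let $\xi_i$ indicate whether $i\in J$. Every $y\in T_i\cap U'$ has $i\in L(y)$, so
\[
\sum_{i\in J}|A_i|\ \ge\ \sum_{i=1}^M\ \sum_{y\in T_i\cap U'}
\Bigl(\xi_i-\sum_{i'\in L(y)\setminus\{i\}}\xi_i\xi_{i'}\Bigr).
\]
If each index is put into $J$ independently with probability $1/(2D)$, the
right-hand side has expectation at least
$|U'|\bigl(\frac1{2D}-\frac D{4D^2}\bigr)=|U'|/(4D)$. The method of conditional
expectations finds a set $J$ attaining this value in polynomial time. We output
the nonempty sets $A_i$.

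It remains to prove \eqref{eq:balance}. Let $\gamma=\epsilon/2$, and let $c$ be
the constant of Lemma~\ref{lem:nc} for closed neighbourhoods in $\DD$. We have
$|A_i|\le\Delta$, and $2M<2^{j+2}$ by \eqref{eq:scale}. With
Lemma~\ref{lem:overlap} this gives
\[
\sum_i|A_i|^{1-\epsilon}\ \ge\ \Delta^{-\epsilon}\,\frac{|U|}{8D}\ \ge\
n^{1-\epsilon}\cdot\frac{2^{j\epsilon/2-\epsilon}}{2560\,c\,j(j+1)}.
\]
The last factor is at least $1$ for all sufficiently large $j$. Since
$2^{j+1}>a$, it suffices to take $a_0$ large enough.
\end{proof}

\section{A Rank-Preserving Recursion}\label{sec:dec}

We now define the sets on which we shall optimise exactly.

\begin{definition}[Collars and decompositions]
An \emph{$r$-collar} in $G$ is a sequence $\mathbf B=(B_0,\dots,B_r)$ with
$B_0\subseteq\dots\subseteq B_r\subseteq V$. Its \emph{rank} is
\[
\max_{0\le i<r}\rk(B_i,V\setminus B_{i+1}).
\]
An \emph{$(r,K)$-decomposition} of a nonempty set $S\subseteq V$ is a rooted binary
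tree whose leaves are the elements of $S$, together with an $r$-collar of rank at
most $K$ for every node. If $U$ is the set of leaves below a node and $\mathbf B$ is
its collar, we require that $U\subseteq B_0$ and $B_r\cap S=U$.
\end{definition}

Collars live in the whole graph and will usually contain many vertices outside
$S$. This allows them to control quantifiers that range over all of $V$.

\begin{theorem}\label{thm:dec}
Let $\CC$ be monadically dependent and $r\ge1$. There are a function $K$ and an
algorithm that, given $G\in\CC$ and an integer $a\ge2$, computes a partition of $V$
and an $(r,K(a))$-decomposition of every part. Its running time is polynomial in
$n$ and $a$. For every $0<\epsilon<1$ there is an $a_0$ such that for $a\ge a_0$
the number of parts is at most $1+2an^\epsilon\ln n$.
\end{theorem}

The proof maintains a collar around each piece. Splitting the piece yields a
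second collar, and we intersect the two. Done naively, this would increase the
rank at every level. We therefore also split a set of vertices that witnesses the
rank of the old collar. Splitting the boundary of a piece in order to keep it
small is a device familiar from approximation algorithms for
tree-width~\cite{RS} and rank-width~\cite{OS}.

A \emph{basis} of a collar $\mathbf B$ is a set $W=W_0\cup\dots\cup W_{r-1}$, where
$W_i\subseteq V\setminus B_{i+1}$ indexes a basis of the column space of
$E[B_i,V\setminus B_{i+1}]$.

\begin{lemma}\label{lem:intersect}
Let $\mathbf B$ be an $r$-collar with basis $W=W_0\cup\dots\cup W_{r-1}$, let
$H=G_Z$, and let $X\subseteq B_0$. Define the $r$-collar $\mathbf B^X$ by
$B_i^X=B_i\cap N_i^H(X)$. Then $B_0^X=X$, and the rank of $\mathbf B^X$ is at most
\[
2^{|Z|+1}+\max_{0\le i<r}|W_i\cap N_r^H(X)|.
\]
\end{lemma}
\begin{proof}
Fix $i<r$ and restrict all columns of $E$ to the rows in $B_i^X$. Let
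$F=V\setminus N_{i+1}^H(X)$. The sets $B_i^X$ and $F$ are disjoint, and $H$ has no
edge between them. By Lemma~\ref{lem:basic}(3), the columns in $F$ span a space of
dimension at most $2^{|Z|+1}$.

Every other column in $V\setminus B_{i+1}^X$ belongs to $V\setminus B_{i+1}$. As
$B_i^X\subseteq B_i$, it is a linear combination of the columns in $W_i$. Hence all
columns in $V\setminus B_{i+1}^X$ are spanned by those in $F$ and those in
$W_i\setminus F\subseteq W_i\cap N_r^H(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
Let $s_0$ be the constant of Theorem~\ref{thm:split} for $\rho=2r$, and put
\[
s=2s_0(a^2+4r^2),\qquad k=2^{s+1},\qquad K(a)=3k.
\]
Note that $k\ge4r$. We describe a recursive procedure. Its input is an $r$-collar
$\mathbf B$ of rank at most $2k$ and a nonempty set $A\subseteq B_0$. Its output is
a nonempty set $S\subseteq A$ with an $(r,3k)$-decomposition, all of whose collars
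are contained in $B_r$.

If $|A|<2a$, the procedure returns a single vertex $v\in A$ with the collar
$(\{v\},\dots,\{v\})$, which has rank at most $1$. Otherwise it performs the
following three steps.

\medskip\noindent\emph{Splitting.}
Compute a basis $W$ of $\mathbf B$, so that $|W|\le2kr$. Apply
Theorem~\ref{thm:split} to $A$ with parameter $a$. If $|W|\ge4r$, also apply it to
$W$ with parameter $2r$. Let $Z$ be the union of the sets obtained, and let
$H=G_Z$. Then $|Z|\le s$. By Lemma~\ref{lem:basic}(1),
\begin{equation}\label{eq:small}
\text{every $2r$-ball of $H$ has at most $|A|/a$ vertices in $A$ and at most $k$
vertices in $W$.}
\end{equation}
If $|W|<4r$, the bound for $W$ holds trivially.

\medskip\noindent\emph{Localising.}
Let $\Gamma$ be the graph on $A$ in which distinct vertices are adjacent if their
distance in $H$ is at most $r$. By \eqref{eq:small}, Theorem~\ref{thm:cover}
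applies to $\Gamma$. It yields sets $A_1,\dots,A_m$ of size at most $|A|/a$ at
pairwise distance greater than $r$ in $H$. Each $A_j$ lies in an $r$-ball of $H$,
so $N_r^H(A_j)$ lies in a $2r$-ball. By \eqref{eq:small} and
Lemma~\ref{lem:intersect}, the collar $\mathbf B^{A_j}$ has rank at most $2k$. We
may therefore call the procedure on $\mathbf B^{A_j}$ and $A_j$. Let $S_j$ be the
set that it returns.

\medskip\noindent\emph{Assembling.}
Let $S=S_1\cup\dots\cup S_m$. For $j=2,\dots,m$, join the tree for
$S_1\cup\dots\cup S_{j-1}$ and the tree for $S_j$ by a new root. Give this root the
collar $\mathbf B^X$, where $X=A_1\cup\dots\cup A_j$. Since $|W_i|\le2k$ for all
$i$, this collar has rank at most $3k$ by Lemma~\ref{lem:intersect}.

The set $B_r^X\subseteq N_r^H(X)$ avoids $A_{j+1},\dots,A_m$, so it meets $S$
exactly in $S_1\cup\dots\cup S_j\subseteq B_0^X$. Similarly, all collars in the
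decomposition of $S_j$ are contained in $N_r^H(A_j)$, and therefore avoid
$S\setminus S_j$. All collars are contained in $B_r$. Thus the output is as
required.

\medskip
The sets on one level of the recursion are disjoint, and their sizes at least
halve from one level to the next. So there are $O(n\log n)$ calls, each taking
polynomial time.

By Lemma~\ref{lem:basic}(2), all graphs $\Gamma$ that occur belong to one class
$\DD=\theta(\CC)$, where $\theta$ depends only on $r$. It is essential here that
$\theta$ does not depend on $|Z|$, and hence not on $a$. The class $\DD$ is
monadically dependent. Let $a_0$ be the constant of Theorem~\ref{thm:cover} for
$\DD$ and $\epsilon$, and suppose that $a\ge a_0$. We claim that
\[
|S|\ge\bigl(|A|/2a\bigr)^{1-\epsilon}.
\]
This is clear if $|A|<2a$. Otherwise, the induction hypothesis and
\eqref{eq:balance} give
$|S|\ge\sum_j(|A_j|/2a)^{1-\epsilon}\ge(|A|/2a)^{1-\epsilon}$.

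To obtain the partition, repeatedly call the procedure on the collar
$(V,\dots,V)$, which has rank $0$, and on the set $A$ of vertices not yet covered.
For $a\ge a_0$, each call covers at least $|A|/(2an^\epsilon)$ new vertices. After
$t$ calls at most $n\exp(-t/(2an^\epsilon))$ vertices remain, and the bound on the
number of parts follows.
\end{proof}

\section{Locality Across a Collar}\label{sec:local}

In this section we solve $\Max\phi$ exactly among the selections over a set with a
decomposition. Neither monotonicity nor monadic dependence is needed for this.

\begin{theorem}\label{thm:exact}
Let $\phi$ be a solution-restricted formula as in \eqref{eq:phi}, let $q\ge1$ bound
the quantifier rank of $\psi$, and let $r=2^{q+1}-1$. There are a constant $c$, a
function $g$ and an algorithm with the following property. Given an instance of
$\Max\phi$ and an $(r,K)$-decomposition of a set $S$, it finds a feasible selection
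over $S$ of maximum weight, if there is one, in time $g(K)N^c$, where $N$ is the
length of the input.
\end{theorem}

\subsection{A Replacement Lemma}

Let $\mathbf B$ be an $r$-collar of rank at most $K$. The \emph{layer} $\lambda(v)$
of a vertex is the least $i$ with $v\in B_i$, or $r+1$ if there is no such $i$. We
colour each vertex $v$ by its layer and, if $i=\lambda(v)<r$, also by the index of
its row among the distinct rows of $E[B_i,V\setminus B_{i+1}]$. This uses at most
$(r+2)2^K$ colours. Let $G^{\mathbf B}$ be the resulting coloured graph.

\begin{lemma}\label{lem:replace}
Let $r=2^{q+1}-1$, and let $\bar X,\bar X'$ be selections over $B_0$ such that
$(G^{\mathbf B},\bar X)\equiv_q(G^{\mathbf B},\bar X')$. Then
$(G,\bar X\cup\bar Y)\equiv_q(G,\bar X'\cup\bar Y)$ for every selection $\bar Y$
over $V\setminus B_r$.
\end{lemma}
\begin{proof}
Fix a winning strategy $\sigma$ for Duplicator in the $q$-round game on
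$(G^{\mathbf B},\bar X)$ and $(G^{\mathbf B},\bar X')$. In the game on
$(G,\bar X\cup\bar Y)$ and $(G,\bar X'\cup\bar Y)$, she classifies each pair of
chosen vertices as \emph{inner} or \emph{outer}. She also maintains integers
$0\le\alpha<\beta\le r+1$ such that after $t$ rounds:
\begin{itemize}
\item $\beta-\alpha=2^{q+1-t}$;
\item the inner pairs form a play according to $\sigma$, and their vertices have
layer at most $\alpha$;
\item each outer pair consists of the same vertex on both sides, and this vertex
has layer at least $\beta$.
\end{itemize}
Initially, $\alpha=0$ and $\beta=r+1$. Suppose that Spoiler chooses $v$, and let
$h=(\alpha+\beta)/2$. If $\lambda(v)\le h$, Duplicator answers according to $\sigma$,
declares the pair inner and sets $\alpha=h$. Her answer has the same colour as $v$,
and thus the same layer. Otherwise she answers with $v$, declares the pair outer and
sets $\beta=h$.

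After $q$ rounds we have $\beta-\alpha=2$. Inner vertices have layer less than $r$,
so they lie in no set of $\bar Y$. Outer vertices have layer at least $2$, so they
lie in no set of $\bar X$ or $\bar X'$. Hence membership in the selections is
preserved. Equality and adjacency are preserved among the inner pairs and among the
outer pairs. Finally, let $(u,u')$ be inner and let $(v,v)$ be outer. For
$i=\lambda(u)=\lambda(u')$ we have $v\notin B_{i+1}$, so $v\ne u,u'$. Since $u$ and
$u'$ have the same row in $E[B_i,V\setminus B_{i+1}]$, we also have
$E(u,v)=E(u',v)$. Thus Duplicator wins.
\end{proof}

\subsection{Dynamic Programming}

The types of Lemma~\ref{lem:replace} at different nodes of a decomposition refer to
different colourings, so we do not try to compose them. We store representatives
instead, in the manner of the Myhill--Nerode method for graphs~\cite{AF}.

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
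We identify each node of the decomposition with its set $U$ of leaves. An
\emph{automaton} consists of a finite set of states for each node, a set of accepting
states at the root, and transition maps. At a leaf $v$, the transition map assigns a
state to each selection over $\{v\}$. At an inner node, it assigns a state to each
pair of states of the two children. An automaton reads a selection over $S$ from the
leaves to the root in the obvious way.

We first construct an automaton for the first-order formula $\psi$, working with
selections that have $p+\ell$ components. For selections $\bar X,\bar X'$ over a node
$U$, write $\bar X\sim_U\bar X'$ if
\[
G\models\psi(\bar X\cup\bar Y)\iff G\models\psi(\bar X'\cup\bar Y)
\qquad\text{for all selections $\bar Y$ over $S\setminus U$.}
\]
Let $\mathbf B$ be the collar of $U$, and let $\tau_U(\bar X)$ be the $q$-type of
$(G^{\mathbf B},\bar X)$. We have $U\subseteq B_0$ and
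$S\setminus U\subseteq V\setminus B_r$. So by Lemma~\ref{lem:replace},
\begin{equation}\label{eq:type}
\tau_U(\bar X)=\tau_U(\bar X')\quad\Longrightarrow\quad\bar X\sim_U\bar X'.
\end{equation}

The states at $U$ will be selections over $U$. At a leaf we take all selections,
with the identity as transition map. At a node $U$ with children $U',U''$, we compute
$\tau_U(\bar R'\cup\bar R'')$ for all states $\bar R'$ at $U'$ and $\bar R''$ at
$U''$. For each type that occurs, we keep one of these unions as a state. The
transition map sends $(\bar R',\bar R'')$ to the state that has the type of
$\bar R'\cup\bar R''$. The number of states at each node is bounded in terms of $K$
and $\phi$.

On input $\bar X$, the state $\bar R$ reached at $U$ satisfies
$\bar R\sim_U\bar X\cap U$. This is clear at the leaves. At an inner node, let
$\bar R',\bar R''$ be the states reached at the children. Applying the induction
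hypothesis to one child at a time, and then \eqref{eq:type}, we get
\[
\bar X\cap U\ \sim_U\ \bar R'\cup(\bar X\cap U'')\ \sim_U\ \bar R'\cup\bar R''
\ \sim_U\ \bar R.
\]
We declare a state at the root accepting if it satisfies $\psi$ in $G$. The automaton
then accepts exactly the selections over $S$ that satisfy $\psi$.

Next we eliminate the set quantifiers of \eqref{eq:phi}, starting with the innermost
one, by the subset construction. The new state at $U$ is the set of old states that
are reached for some choice of the quantified set within
$U\cap(X_1\cup\dots\cup X_p)$. The choices in the two subtrees are independent, so
this set is determined by the corresponding sets at the children. For an existential
quantifier, a set at the root is accepting if it contains an accepting state. For a
universal quantifier, all its states must be accepting. After $\ell$ steps we have an
automaton that accepts exactly the feasible selections over $S$. Its number of states
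at each node is still bounded in terms of $K$ and $\phi$.

Finally, for every node $U$ and every reachable state, we compute a selection over $U$
of maximum weight that leads to this state. As weights are additive, this can be done
from the leaves to the root. We return the best selection stored for an accepting
state.

The tree has fewer than $2n$ nodes. At each node we compute a number of $q$-types that
is bounded in terms of $K$ and $\phi$, over a vocabulary whose size is bounded in the
same way. This gives the stated running time.
\end{proof}

\section{The Main Algorithm}\label{sec:alg}

The following theorem contains Theorem~\ref{thm:main} as the case $p=1$, $\ell=0$.

\begin{theorem}\label{thm:general}
Let $\CC$ be monadically dependent, and let $\phi$ be a solution-restricted formula
that is monotone on $\CC$. There is a deterministic polynomial-time algorithm that
approximates $\Max\phi$ within a factor of $n^{o(1)}$ on $\CC$.
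\end{theorem}
\begin{proof}
Let $r$ be as in Theorem~\ref{thm:exact}. For an integer $a\ge2$, consider the
following algorithm $\mathcal A_a$. It computes the partition $S_1,\dots,S_t$ of
Theorem~\ref{thm:dec}, applies Theorem~\ref{thm:exact} to every part, and returns the
heaviest of the selections found.

Let $\bar X$ be an optimal selection. By monotonicity, every $\bar X\cap S_j$ is
feasible. Moreover, $w(\bar X)=\sum_jw(\bar X\cap S_j)$. Hence $\mathcal A_a$ returns
a feasible selection of weight at least $w(\bar X)/t$. On inputs of length $N\ge n$ it
runs in time $f(a)N^d$, for some function $f$ and some constant $d$ that does not
depend on $a$.

The final algorithm first finds the best feasible selection over a single vertex,
which is an $n$-approximation by the same argument. Then, for $a=2,\dots,n$, it runs
$\mathcal A_a$ for at most $N^{d+1}$ steps. It returns the heaviest selection obtained.
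This takes polynomial time.

Fix $0<\epsilon<1$, and let $a\ge2$ be at least the constant $a_0$ of
Theorem~\ref{thm:dec}. For all $n\ge\max\{a,f(a)\}$, the run of $\mathcal A_a$ is
completed, so the approximation ratio is at most $1+2an^\epsilon\ln n$. This is at most
$n^{2\epsilon}$ for large $n$. Since $\epsilon$ was arbitrary, the ratio is $n^{o(1)}$.
\end{proof}

The algorithm depends on $\CC$ only through the constant $s_0$ and the exponent $d$. In
particular, the constants of Lemma~\ref{lem:nc} are used only in the analysis and need
not be computable.

\begin{corollary}\label{cor:colour}
Let $\CC$ be monadically dependent, and let $\phi(X)$ be a solution-restricted formula
with one free variable that is monotone on $\CC$ and holds for all singletons. The least
number of feasible sets partitioning $V$ can be approximated within $n^{o(1)}$ in
polynomial time on $\CC$.
\end{corollary}
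\begin{proof}
Let $\chi$ be the optimum and let $\rho=n^{o(1)}$ be the ratio in
Theorem~\ref{thm:general}. Give weight $1$ to the uncovered vertices and weight $0$ to
the others. The algorithm finds a feasible set containing at least a $1/(\rho\chi)$
fraction of the uncovered vertices. By monotonicity, we may remove the covered vertices
from it. After at most $1+\rho\chi\ln n$ rounds all vertices are covered.
\end{proof}

This applies, for example, to the chromatic number, the distance-$d$ chromatic number
and the vertex arboricity. We finish with the lower bound.

\medskip
\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Dreier, M\"ahlmann and Toru\'nczyk~\cite{DMT24} proved that a hereditary class $\CC$ that
is not monadically dependent efficiently interprets all graphs. That is, there are
first-order formulas $\alpha(x)$ and $\beta(x,y)$ and a polynomial-time algorithm that
maps every graph $F$ to a graph $G\in\CC$ in which $\alpha$ and $\beta$ define the
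vertices and edges of a copy of $F$. Choose $b$ such that $|V(G)|\le|V(F)|^b$ whenever
$|V(F)|\ge2$. The formula
\[
\phi(X)=\forall x\bigl(X(x)\to\alpha(x)\bigr)\wedge
\forall x\forall y\bigl(X(x)\wedge X(y)\wedge x\ne y\to\neg\beta(x,y)\bigr)
\]
is monotone, and its feasible sets in $G$ are the independent sets of the copy of $F$.
An $n^{1/(2b)}$-approximation for $\Max\phi$ on $\CC$ thus approximates the independence
number of $F$ within $|V(F)|^{1/2}$. This is NP-hard by Zuckerman's theorem~\cite{Zuc}.
\end{proof}

\section{Conclusion}

Unless $\mathrm P=\mathrm{NP}$, a hereditary class admits polynomial-time
$n^{o(1)}$-approximations for all monotone first-order maximisation problems if and only
if it is monadically dependent. So this form of approximability has the same boundary as
fixed-parameter tractable model checking. In particular, Dvo\v r\'ak's question for
nowhere dense classes has a positive answer.

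The degree of the polynomial in our running time depends on the class and on the formula,
because we search for splitting sets and compute types by brute force. We have not tried
to remove this dependence, and it would be interesting to know whether almost linear time
is possible.

Our argument uses that a solution can be cut into feasible pieces, and it says nothing
about minimisation problems whose feasible sets are closed under supersets. Whether all
such first-order problems can be approximated within $n^{o(1)}$ on monadically dependent
classes is a question that we leave open.

\begin{thebibliography}{99}

\bibitem{AF}
K.~Abrahamson and M.~Fellows.
Finite automata, bounded treewidth and well-quasiordering.
In \emph{Graph Structure Theory}, Contemporary Mathematics 147, AMS, 1993.

\bibitem{AA}
H.~Adler and I.~Adler.
Interpreting nowhere dense graph classes as a classical notion of model theory.
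\emph{European Journal of Combinatorics}, 36:322--330, 2014.

\bibitem{BBDW}
P.~Berg\'e, \'E.~Bonnet, H.~D\'epr\'es, and R.~Watrigant.
Approximating highly inapproximable problems on graphs of bounded twin-width.
In \emph{STACS}, 2023.

\bibitem{Sep}
\'E.~Bonnet, S.~Braunfeld, I.~Eleftheriadis, C.~Geniet, N.~M\"ahlmann,
Mi.~Pilipczuk, W.~Przybyszewski, and S.~Toru\'nczyk.
Separability properties of monadically dependent graph classes.
In \emph{ICALP}, 2025.

\bibitem{BDG}
\'E.~Bonnet, J.~Dreier, J.~Gajarsk\'y, S.~Kreutzer, N.~M\"ahlmann, P.~Simon,
and S.~Toru\'nczyk.
Model checking on interpretations of classes of bounded local cliquewidth.
In \emph{LICS}, 2022.

\bibitem{BKTW}
\'E.~Bonnet, E.~J.~Kim, S.~Thomass\'e, and R.~Watrigant.
Twin-width I: tractable FO model checking.
\emph{Journal of the ACM}, 69(1), 2022.

\bibitem{DGKS}
A.~Dawar, M.~Grohe, S.~Kreutzer, and N.~Schweikardt.
Approximation schemes for first-order definable optimisation problems.
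In \emph{LICS}, pages 411--420, 2006.

\bibitem{DEM}
J.~Dreier, I.~Eleftheriadis, N.~M\"ahlmann, R.~McCarty, Mi.~Pilipczuk,
and S.~Toru\'nczyk.
First-order model checking on monadically stable graph classes.
In \emph{FOCS}, 2024.

\bibitem{NC}
J.~Dreier, N.~M\"ahlmann, R.~McCarty, Mi.~Pilipczuk, and S.~Toru\'nczyk.
Neighborhood complexity and radius-1 merge-width in monadically dependent graph
classes. arXiv:2607.10941, 2026.

\bibitem{DMPT26}
J.~Dreier, N.~M\"ahlmann, Mi.~Pilipczuk, and S.~Toru\'nczyk.
Monadically dependent graph classes have almost bounded merge-width.
arXiv:2611.06804, 2026.

\bibitem{DMT24}
J.~Dreier, N.~M\"ahlmann, and S.~Toru\'nczyk.
Flip-breakability: a combinatorial dichotomy for monadically dependent graph classes.
In \emph{STOC}, 2024.

\bibitem{DMT26}
J.~Dreier, N.~M\"ahlmann, and S.~Toru\'nczyk.
First-order model checking on monadically dependent graph classes.
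arXiv:2611.08143, 2026.

\bibitem{Dvo13}
Z.~Dvo\v r\'ak.
Constant-factor approximation of the domination number in sparse graphs.
\emph{European Journal of Combinatorics}, 34(5):833--840, 2013.

\bibitem{Dvo22}
Z.~Dvo\v r\'ak.
Approximation metatheorems for classes with bounded expansion.
In \emph{SWAT}, 2022. arXiv:2103.08698.

\bibitem{EFT}
H.-D.~Ebbinghaus, J.~Flum, and W.~Thomas.
\emph{Mathematical Logic}. Springer, 2nd edition, 1994.

\bibitem{GKS}
M.~Grohe, S.~Kreutzer, and S.~Siebertz.
Deciding first-order properties of nowhere dense graphs.
\emph{Journal of the ACM}, 64(3), 2017.

\bibitem{HW}
D.~Haussler and E.~Welzl.
$\epsilon$-nets and simplex range queries.
\emph{Discrete \& Computational Geometry}, 2:127--151, 1987.

\bibitem{OS}
S.~Oum and P.~Seymour.
Approximating clique-width and branch-width.
\emph{Journal of Combinatorial Theory, Series B}, 96(4):514--528, 2006.

\bibitem{PY}
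C.~H.~Papadimitriou and M.~Yannakakis.
Optimization, approximation, and complexity classes.
\emph{Journal of Computer and System Sciences}, 43:425--440, 1991.

\bibitem{RS}
N.~Robertson and P.~Seymour.
Graph minors XIII: the disjoint paths problem.
\emph{Journal of Combinatorial Theory, Series B}, 63(1):65--110, 1995.

\bibitem{Tor}
S.~Toru\'nczyk.
Flip-width: cops and robber on dense graphs.
In \emph{FOCS}, 2023.

\bibitem{Zuc}
D.~Zuckerman.
Linear degree extractors and the inapproximability of Max Clique and Chromatic Number.
\emph{Theory of Computing}, 3:103--128, 2007.

\end{thebibliography}
\end{document}
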